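\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\widehat{\mathbb C}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Cannon's combinatorial moduli and square tilings converge\\ for non-flat conformal subdivision rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

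\begin{document}
\maketitle

\begin{abstract}
Cannon's combinatorial Riemann mapping theorem recovers a conformal structure from a sequence of tilings, up to a bounded distortion. We prove an exact version for self-similar tilings. These may come from a primitive conformal finite subdivision rule of bounded valence, or from a postcritically finite rational map whose Julia set is the sphere. We exclude only the \emph{flat} tilings, which for rational maps can arise only from Latt\`es maps. There is a constant $\sigma$ such that Cannon's two moduli of every ring converge to $\sigma^{-1}$ and $\sigma$ times its conformal modulus. The square tilings of Schramm and of Cannon, Floyd and Parry converge to the Riemann map, with one coordinate multiplied by $\sigma$.

Under a weaker non-flatness condition, simple random walk on the tilings converges, with its time parameterization, to a time change of Brownian motion, and the circle packings converge. All of this applies to the pentagonal rule and to the snowsphere.

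The method is a deterministic version of the one Gwynne, Miller and Sheffield used for mated-CRT maps. We place the tilings in an a priori embedding, in which tile sizes vary without bound, and we homogenize the environment seen from a Lebesgue typical point.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and main results}

In his work on hyperbolic groups, Cannon~\cite{Can} asked when a sequence of finer and finer tilings of a surface determines a conformal structure. He attached two combinatorial moduli to each ring. Under two axioms, he constructed coordinates in which these moduli are eventually within a constant factor of the conformal modulus. The weights that realize a combinatorial modulus of a quadrilateral are the side lengths of a tiling of a rectangle by squares. This is the \emph{finite Riemann mapping theorem} of Schramm~\cite{Sch} and of Cannon, Floyd and Parry~\cite{CFP94}.

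These theorems leave open two questions.
\begin{enumerate}
\item Do the combinatorial moduli converge, and do they determine the conformal modulus exactly?
\item Do the finite Riemann maps converge to the classical one?
\end{enumerate}
Lattice tilings are discouraging: their square tilings need not approximate a conformal map~\cite{Sch,CFP08}. We show that, among the self-similar tilings below, this failure occurs only for tilings that carry a Euclidean structure with finitely many tile directions. For all the others both questions have positive answers, up to a single constant.

\subsubsection{Self-similar tilings}\label{sec-settings}

A \emph{tiling} is a finite cell decomposition of the oriented sphere whose closed $2$-cells, the \emph{tiles}, are Jordan polygons. We consider sequences $(X_n)_{n\ge0}$ of tilings of two kinds.
\begin{enumerate}
\item[(I)] \textbf{Subdivision rules.} Each $X_{n+1}$ subdivides $X_n$, the vertex degrees are bounded, and the mesh tends to $0$. Say that tiles $T\in X_n$ and $T'\in X_m$ have the same \emph{type} if an orientation-preserving homeomorphism $T\to T'$ carries $X_{n+k}$ to $X_{m+k}$ for all $k\geq 0$. We assume that there are finitely many types, as is the case for a finite subdivision rule~\cite{CFP01}. We assume \emph{primitivity}: for some $k$, the $k$th subdivision of each tile contains every type. Finally, we assume that $(X_n)$ is conformal in Cannon's sense; all that we use of this is~\eqref{eq-cannon}.
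\item[(II)] \textbf{Rational maps.} Let $f$ be a postcritically finite rational map of degree at least $2$ with no periodic critical point. Let $X_0$ be any tiling of $\Sph$ with piecewise smooth edges whose vertices include the postcritical set, and put $X_n=f^{-n}(X_0)$. These tilings need not be nested.
\end{enumerate}

A \emph{similarity of shift $j\in\mathbb Z$} is an orientation-preserving homeomorphism $g:U\to U'$ between connected open sets that, for all large $n$, maps the vertices and the $1$-skeleton of $X_n$ in $U$ onto those of $X_{n+j}$ in $U'$. In setting (I), the sphere can be identified with $\Sph$ so that all similarities are conformal (Proposition~\ref{prop-apriori}). We fix such an identification and call it the \textbf{a priori embedding}. In setting (II), the a priori embedding is the given one. In both settings, $\Gamma_j$ denotes the set of conformal similarities of shift $j$.

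\begin{defn}
For an integer $q\ge1$, the sequence $(X_n)$ is \emph{$q$-flat} if there are a disk $U$ and a univalent map $\psi:U\to\C$ with the following property. For each $g\in\Gamma_0$ with domain and range in $U$, the map $\psi\circ g\circ\psi^{-1}$ has the form $z\mapsto az+b$ with $a^q>0$. The sequence is \emph{flat} if it is $q$-flat for some $q$.
\end{defn}

The dyadic subdivision of the square grid is flat. The next result shows that flatness is exceptional in the standard families.

\begin{prop}\label{prop-flat}
\begin{enumerate}
\item[(a)] In setting (II), if $(X_n)$ is flat then $f$ is a Latt\`es map. If $(X_n)$ is $2$-flat, the orbifold of $f$ has signature $(2,2,2,2)$.
\item[(b)] In setting (I), suppose that all tiles are $p$-gons and are subdivided in one rotationally symmetric pattern. If a vertex of some $X_n$ lies in the interior of a tile of $X_0$ and has degree $d$ with $1/p+1/d\ne1/2$, then $(X_n)$ is not flat.
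\end{enumerate}
\end{prop}

A rotationally symmetric one-tile rule with bounded degrees and mesh tending to $0$ is automatically conformal~\cite{CFP06}. So our theorems apply to the pentagonal rule~\cite{BS,CFP01}. They also apply to the snowsphere~\cite{Mey}, in which a square is cut into nine squares and the middle one is replaced by five faces of a cube.

\subsubsection{Combinatorial moduli and square tilings}

A \emph{weight} is a function $\rho\ge0$ on the tiles of $X_n$, and its \emph{area} is $\sum_T\rho(T)^2$. The \emph{length} of a curve is the sum of $\rho(T)$ over the tiles it meets. A \emph{ring} $A$ is the closed region between two disjoint Jordan curves. Its conformal modulus is normalized by $\Mod\{1\le|z|\le R\}=\frac1{2\pi}\log R$. Cannon's moduli $M_n(A)$ and $m_n(A)$ are defined as follows.
\begin{itemize}
\item $1/M_n(A)$ is the least area of a weight that gives length at least $1$ to every curve in $A$ joining the two boundary components.
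\item $m_n(A)$ is the least area of a weight that gives length at least $1$ to every non-contractible closed curve in $A$.
\end{itemize}

A \emph{quadrilateral} $Q$ is a closed Jordan domain whose boundary is divided into bottom, right, top and left sides. It has a unique conformal map $F$ onto a rectangle $[0,w]\times[0,1]$ that respects the sides. An \emph{approximation} of $Q$ is a sequence of quadrilaterals $Q_n$, each a union of tiles of $X_n$ with corners at vertices, such that $Q_n$ and its four sides converge to $Q$ and its four sides in the Hausdorff distance. In setting (I) one may take for $Q_n$ the subdivisions of a fixed tiled quadrilateral.

A chain of tiles in $Q_n$ is \emph{fat} if consecutive tiles share an edge, and \emph{skinny} if they share at least a point. A fat chain starts or ends at a side if its first or last tile has an edge in that side. For a skinny chain a common point suffices. The length of a chain is the sum of the weights of its tiles.

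Let $\rho_n$ be the weight of least area that gives length at least $1$ to every fat chain from bottom to top, and let $a_n$ be its area. Let $y_n(T)$ be the least length of a fat chain from the bottom to $T$. Let $x_n(T)$ be the least length of a skinny chain from the left side to $T$. In the \textbf{square tiling} of $[0,a_n]\times[0,1]$ given by~\cite{Sch,CFP94}, a tile $T$ of positive weight becomes the square of side $\rho_n(T)$ with upper right corner $(x_n(T),y_n(T))$.

\begin{thm}\label{thm-main}
In setting (I) or (II), suppose that $(X_n)$ is not flat. There is a constant $\sigma\in(0,1]$, equal to $1$ if all degrees are at most $3$, for which the following hold as $n\to\infty$.
\begin{enumerate}
\item For every ring $A$,
\[
M_n(A)\to\sigma^{-1}\Mod A\qquad\text{and}\qquad m_n(A)\to\sigma\Mod A .
\]
In particular, $\sqrt{M_n(A)m_n(A)}\to\Mod A$.
\item For every quadrilateral $Q$ and every approximation of it, $a_n\to\sigma w$. Moreover, if $T_z$ is any tile of $X_n$ containing $z$, then
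\[
\big(x_n(T_z),y_n(T_z)\big)\to\big(\sigma\re F(z),\im F(z)\big)
\]
locally uniformly in the interior of $Q$.
\end{enumerate}
\end{thm}

\subsubsection{Random walk and circle packing}

Let $|X_n|$ be the number of edges of $X_n$, and let $\mu_n$ give mass $\deg(x)/(2|X_n|)$ to each vertex $x$. These measures converge weakly to a measure $\mu$ (Lemma~\ref{lem-measure}). In setting (II), $\mu$ is the measure of maximal entropy of $f$.

Let $\mathcal T_n$ be the barycentric subdivision of $X_n$. If every $X_n$ is a simplicial triangulation, one may instead take $\mathcal T_n=X_n$ for all $n$.

\begin{thm}\label{thm-walk}
In setting (I) or (II), suppose that $(X_n)$ is not $2$-flat.
\begin{enumerate}
\item There is a constant $\sigma_{\rm g}>0$ with the following property. Let $Y^n$ be simple random walk on the $1$-skeleton of $X_n$, with $Y^n_0\to z\in\Sph$. Then $(Y^n_{\lfloor2|X_n|t\rfloor})_{t\ge0}$ converges in law, for the local uniform topology, to the time change of spherical Brownian motion from $z$ whose Dirichlet form on $L^2(\mu)$ is $\sigma_{\rm g}\int|\nabla u|^2$.
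\item The circle packing $\{D_x\}$ of $\mathcal T_n$ can be normalized by a M\"obius map so that
\[
\max_x\sup_{z\in D_x}\dist(z,x)\to0 ,
\]
where $x$ ranges over the vertices of $\mathcal T_n$ in the a priori embedding.
\end{enumerate}
\end{thm}

\begin{remark}
Non-flatness is needed even for the existence of a limit. Remark~\ref{rem-lattes} describes a Latt\`es map whose circle packings have uncountably many subsequential limits.
\end{remark}

\subsection{From subdivision rules to a scale-free environment}

Gwynne, Miller and Sheffield~\cite{GMS1} proved that the Tutte embedding of the mated-CRT map converges by comparing it with an a priori embedding. In that embedding the cells have very different sizes, so the environment is not stationary. Their argument rests on three facts. The environment seen from a Lebesgue typical point is ergodic once scale is forgotten. The squared diameter of a cell is controlled by its area, so smooth functions have bounded discrete energy. Finally, rotational invariance makes the limit isotropic.

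We follow the same plan. For us the second fact comes from the Koebe distortion theorem, and the first from the fact that one fixed pattern reappears near every point at every scale. The third fact has no direct counterpart, since our tilings are deterministic. In its place we show that any preferred direction of the limit, magnified at a Lebesgue point, yields a flat chart (Appendix~\ref{sec-ergodic}).

Two further points are specific to our problem. Cannon's moduli come from energies that are not quadratic, so no random walk describes them and a finite rotational symmetry does not force isotropy. We therefore homogenize the energies themselves, and show that every non-constant Fourier mode of the limiting integrand vanishes. Also, ergodicity identifies the limit only up to a constant, which could depend on the subsequence. We remove this dependence by copying a near-optimal function from one level into every tile of another level.

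\subsection{Scaling limit for discrete energies}

We use three energies. Each is a sum over tiles of a term $E_T(v)$, which depends on the values of a function $v$ at the \emph{sites} of $T$. Write $\osc_Tv$ for the difference between the largest and the smallest of these values.
\begin{enumerate}
\item \textbf{Fat energy.} There is one site in the interior of each edge, and $E_T(v)=(\osc_Tv)^2$.
\item \textbf{Skinny energy.} The sites are the vertices, and $E_T(v)=(\osc_Tv)^2$.
\item \textbf{Graph energy.} The sites are the vertices, and $E_T(v)=\frac12\sum(v(x)-v(y))^2$, summed over the edges $xy$ of $T$.
\end{enumerate}
In each case $E_T^{1/2}$ is a seminorm comparable to $\osc_T$, and two tiles that share an edge share a site. For open $U\subset\Sph$, put
\[
E_n(v,U)=\sum_{T\in X_n,\ T\subset U}E_T(v),\qquad E_n(v)=E_n(v,\Sph).
\]
Choose a site $x_T$ in each tile, and let $\bar v$ be the function equal to $v(x_T)$ on $\inte T$.

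\begin{thm}\label{thm-hom}
Fix one of the three energies. Suppose that $(X_n)$ is not flat or, for the graph energy, only that it is not $2$-flat. Then there is a constant $\sigma>0$ such that the following hold for every open $U\subset\Sph$.
\begin{enumerate}
\item[(i)] If, along a subsequence, $\bar v_n\to u$ in $L^2_{\rm loc}(U)$ and $E_n(v_n,U)$ is bounded, then $\sigma\int_U|\nabla u|^2\le\liminf E_n(v_n,U)$ along that subsequence.
\item[(ii)] For every smooth $\phi$ on $\Sph$ and every $\ep>0$, there are functions $\chi_n$ on the sites, vanishing outside a fixed compact subset of $U$, such that $\bar\chi_n\to0$ in $L^2$ and
\[
\limsup_{n\to\infty}E_n(\phi+\chi_n,U)\le\sigma\int_U|\nabla\phi|^2+\ep .
\]
\end{enumerate}
\end{thm}

We denote the three constants by $\sigma_{\rm f}$, $\sigma_{\rm s}$ and $\sigma_{\rm g}$. Planar duality will give $\sigma_{\rm f}\sigma_{\rm s}=1$, and the constant in Theorem~\ref{thm-main} is $\sigma_{\rm f}$.

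\subsection{Related works}

Comparisons up to constants between combinatorial and analytic moduli are due to Cannon~\cite{Can}, Bonk and Kleiner~\cite{BK}, and Ha\"issinsky~\cite{Hai}. The last two papers also extract subsequential limits of circle packings. We know of no subdivision rule for which the square tilings were previously shown to approximate the Riemann map. The electrical square tiling is a different construction; its convergence on the square lattice is proved in~\cite{GP}.

The closest precedent for our rigidity argument is due to Kenyon and Stephenson~\cite{KS}. They show that the conformal tilings associated with a Euclidean substitution tiling converge in shape, by magnifying a quasiconformal limit at a point of differentiability. They do not treat moduli or energies. Appendix~\ref{sec-ergodic} is also a variant of the classical argument against invariant line fields~\cite{Sul,McM}. The idea that dense rotations can make a non-quadratic quantity isotropic appears in the work of Radin and Sadun on pinwheel tilings~\cite{RS}.

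Murugan~\cite{Mur} proved sub-Gaussian heat kernel bounds for graphs and fractal spheres of the kind considered here. Those bounds hold up to constants and do not identify a scaling limit of the walk. Bowers and Stephenson~\cite{BS} approximate the pentagonal tiling by circle packings of hexagonal refinements of a fixed complex. Luo and Zhang~\cite{LZ} prove exponential convergence of circle packings for rules that never subdivide an edge, a class disjoint from ours.

The general theorem behind~\cite{GMS1} is in~\cite{GMS2}. It concerns random walk modulo time change in a random environment, and we do not use it. For recent embedding theorems for other random maps, see~\cite{Hol,HY}. The compactness argument in Section~\ref{sec-compact} is the standard localization method of $\Gamma$-convergence~\cite{DM}, which was applied to lattice energies in~\cite{AC}.

\section{Preliminaries}

\subsection{Basic definitions}

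Distances and $L^2$ norms are spherical. Dirichlet integrals do not depend on the choice of conformal coordinate. The symbols $c$ and $C$ denote positive constants that do not depend on the level or the tile, and $a\asymp b$ means $cb\le a\le Cb$. We write $U'\Subset U$ if the closure of $U'$ is a compact subset of $U$.

The diameter of a tile $T$ is $d_T$. The \emph{patch} of $T\in X_n$ consists of the tiles of $X_n$ that meet $T$. The interior $\cN(T)$ of their union is a connected neighborhood of $T$. The tiles that meet a connected compact set are joined to one another by fat chains of such tiles, because this is true of the tiles containing any one point.

In setting (II) we use the following standard facts~\cite{BM}. Each $X_n$ is a tiling, and $f^n$ maps each of its tiles homeomorphically onto a tile of $X_0$. The mesh tends to $0$, and the local degrees of the iterates of $f$ are bounded. Every nonempty open set is mapped onto $\Sph$ by all high iterates.

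\subsection{The a priori embedding}

\begin{lem}\label{lem-type}
There are finitely many \emph{model tiles} $T_a\in X_{n_a}$ with the following property. For each $T\in X_n$ there are an index $a$ and a similarity $g_T:\cN(T_a)\to\cN(T)$ with $g_T(T_a)=T$ that carries $X_{n_a+k}$ to $X_{n+k}$ for all $k\ge0$. In setting (II), $g_T$ is conformal.
\end{lem}

\begin{proof}
Identify each tile with one of finitely many reference tiles. In setting (I), use a homeomorphism as in the definition of types. In setting (II), use $f^n$. Label each tile and its corners by their images. Since degrees are bounded, there are finitely many labeled patches up to oriented isomorphism.

An isomorphism of labeled patches determines a homeomorphism on each tile, and these agree on common edges. In setting (I), this is because they match, in order, the vertices of all later levels, which are dense in the edge. In setting (II), it is because $f^n$ is injective on each edge. In that setting the resulting map satisfies $f^n\circ g_T=f^{n_a}$, so it is conformal.
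\end{proof}

In setting (I), Cannon's theorem~\cite{Can} provides an oriented identification of the sphere with $\Sph$ and a constant $K$ such that, for every ring $A$,
\begin{equation}\label{eq-cannon}
K^{-1}\Mod A\le\liminf_n M_n(A)\le\limsup_nM_n(A)\le K\Mod A .
\end{equation}
We improve this identification using an argument of Sullivan~\cite{Sul} and Tukia~\cite{Tuk}.

\begin{prop}\label{prop-apriori}
In setting (I), all similarities become conformal after a quasiconformal change of coordinates.
\end{prop}

\begin{proof}
If $g$ is a similarity of shift $j$ and $A$ is a ring in its domain, then $M_n(A)=M_{n+j}(g(A))$ for large $n$. By~\eqref{eq-cannon}, $g$ changes moduli of rings by a factor of at most $K^2$, so it is $K^2$-quasiconformal.

For each disk in a countable base, choose countably many similarities defined on it that are dense among all such similarities for locally uniform convergence. Let $\mathcal G$ be the countable family that they and the identity generate under inversion and composition. Quasiconformal maps preserve null sets. So there is a $\mathcal G$-invariant set of full measure on which all elements of $\mathcal G$ have invertible differentials.

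For $z$ in this set, let $\Sigma(z)$ be the set of pullbacks of the standard conformal structure by the differentials at $z$ of elements of $\mathcal G$. This is a uniformly bounded subset of the hyperbolic plane of conformal structures at $z$, and $\Sigma(z)=g^*\Sigma(g(z))$ for $g\in\mathcal G$. Its circumcenter therefore defines a bounded, measurable, $\mathcal G$-invariant conformal structure. Straighten this structure by the measurable Riemann mapping theorem. The elements of $\mathcal G$ become conformal, and every similarity is locally a uniform limit of them.
\end{proof}

\subsection{Geometry of the embedded tiles}

\begin{lem}\label{lem-geom}
There are $c,\theta\in(0,1)$ such that the following hold for all $n$ and all $T\in X_n$.
\begin{enumerate}
\item[(a)] The interior of $T$ contains a disk $B_T$ of radius $cd_T$, and $\cN(T)$ contains the $cd_T$-neighborhood of $T$. If $S\in X_n$ meets $T$, then $d_S\asymp d_T$.
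\item[(b)] A disk of radius $r$ meets at most $C$ tiles of $X_n$ of diameter greater than $r$.
\item[(c)] $d_T\ge c\theta^n$.
\item[(d)] The boundary of $T$ has zero area.
\item[(e)] There are a bounded disk $B\subset\C$ and an integer $j_0$, independent of $T$ and $n$, and a map $h_T:B\to\inte T$ in $\Gamma_{n+j_0}$ with $\dist(h_T(z),h_T(z'))\asymp d_T|z-z'|$.
\end{enumerate}
\end{lem}

\begin{proof}
For all but finitely many $T$, the image of $g_T$ lies in a hemisphere. By the Koebe distortion theorem, on each compact subset of $\cN(T_a)$ the map $g_T$ multiplies distances by a factor comparable to $d_T$. Together with the Koebe quarter theorem, this gives (a).

For (b), suppose first that one of the tiles has $cd_T>2r$. Then the disk lies in $\cN(T)$ and meets boundedly many tiles. Otherwise all the tiles in question have diameter comparable to $r$, and we count the disjoint disks $B_T$.

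For (c), let $S\in X_{n+1}$ meet $T$. Either $S\not\subset\cN(T)$, or $g_T^{-1}(S)$ is one of finitely many tiles contained in $\cN(T_a)$. In both cases $d_S\ge cd_T$, and we iterate.

Part (d) is clear in setting (II). In setting (I), let $z\in\partial T$ and let $S$ be a tile of a later level containing $z$. Then $B_S$ misses $\partial T$. So $\partial T$ has no density point.

For (e), let $U_*$ be the interior of a tile of $X_0$. For all large $j$, a given nonempty open set contains the image of $U_*$ under an element of $\Gamma_j$. In setting (I) this follows from primitivity. In setting (II), use an inverse branch of $f^j$ whose image meets a smaller disk inside the open set. Apply this to each $\inte T_a$ with $j=n_a+j_0$, for one large $j_0$. Then compose with $g_T$ and restrict to a disk $B\Subset U_*\cap\C$.
\end{proof}

Part (a) gives $d_T^2\le C\operatorname{area}(T)$, which we use repeatedly. For example, for smooth $\phi$ we have $E_T(\phi)\le C\int_{B_T}(|\nabla\phi|^2+o(1))$ uniformly in $T\in X_n$. Hence, for every open $U$,
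\begin{equation}\label{eq-smooth}
\limsup_n E_n(\phi,U)\le C\int_U|\nabla\phi|^2 .
\end{equation}

Part (a) also provides a partition of unity $(\eta_T)_{T\in X_n}$ such that $\eta_T$ is supported in $\cN(T)$ and is $C/d_T$-Lipschitz. Put $I_nv=\sum_Tv(x_T)\eta_T$. On each tile $T$,
\begin{equation}\label{eq-interp}
|I_nv-v(x_T)|+d_T|\nabla I_nv|\le C\sum_{S\cap T\ne\emptyset}\osc_Sv .
\end{equation}
Suppose that $E_n(v_n,U)$ is bounded and that $\bar v_n$ is bounded in $L^2_{\rm loc}(U)$. By~\eqref{eq-interp}, $I_nv_n$ is bounded in $H^1_{\rm loc}(U)$ and $I_nv_n-\bar v_n\to0$ in $L^2_{\rm loc}(U)$. So $(\bar v_n)$ is precompact in $L^2_{\rm loc}(U)$, and along any subsequence with limit $u$,
\begin{equation}\label{eq-coercive}
\int_U|\nabla u|^2\le C\liminf E_n(v_n,U).
\end{equation}

Next we record a discrete length--area estimate.

\begin{lem}\label{lem-circle}
For each small $r>0$ there is $n(r)$ with the following property. If $n\ge n(r)$, $z\in\Sph$ and $\rho$ is a weight on $X_n$, then some circle $\partial B(z,s)$ with $r<s<\sqrt r$ has length at most $C\big(\sum_T\rho(T)^2/\log(1/r)\big)^{1/2}$.
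\end{lem}

\begin{proof}
Take $n$ so large that the mesh is less than $r/2$. The integral of the length against $ds/s$ is at most $\sum\rho(T)d_T/\dist(z,T)$, summed over the tiles that meet one of the circles. For these tiles, $\sum d_T^2/\dist(z,T)^2\le C\log(1/r)$, by comparison with the integral of $\dist(z,\cdot)^{-2}$ over the disks $B_T$. Apply Cauchy--Schwarz and divide by $\int_r^{\sqrt r}ds/s$.
\end{proof}

Let $\widetilde\mu_n$ be the probability measure that, for each corner of each tile $T\in X_n$, spreads mass $1/(2|X_n|)$ uniformly on $B_T$.

\begin{lem}\label{lem-measure}
There is $\lambda>1$ such that $\lambda^{-n}|X_n|$ has a positive finite limit. The measures $\mu_n$ and $\widetilde\mu_n$ converge weakly to a measure $\mu$ of full support, and $\mu(g(V))=\lambda^{-j}\mu(V)$ for $g\in\Gamma_j$ and Borel $V$ in the domain of $g$. There is $\alpha\in(0,1]$ such that each of $\mu$ and $\widetilde\mu_n$ gives mass at most $Cr^\alpha$ to every disk of radius $r$.
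\end{lem}

\begin{proof}
In setting (I), apply the Perron--Frobenius theorem to the matrix that counts the children of each type. It shows that the number of corners of tiles of $X_n$ inside any fixed tile is asymptotic to a positive multiple of $\lambda^n$. Since the mesh tends to $0$, we get $\lambda>1$, weak convergence and full support. In setting (II), take $\lambda=\deg f$ and use the equidistribution of the preimages of a point~\cite{Lyu}, for one point inside each tile of $X_0$.

For continuous $\phi$ with compact support in the range of $g$, and $n$ large, we have $|X_{n+j}|\int\phi\,d\mu_{n+j}=|X_n|\int\phi\circ g\,d\mu_n$. This gives the scaling rule.

Decrease $\theta$ so that $\lambda^{-1}=\theta^\alpha$ with $\alpha\le1$, and consider a small disk $B(z,r)$. It meets boundedly many tiles with $d_T>r$. Each of these contributes at most $C\lambda^{-n}(r/d_T)^\alpha\le Cr^\alpha$ to its $\widetilde\mu_n$-mass.

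The other tiles that it meets lie in $B(z,2r)$, and they exist only if $r\ge c\theta^n$. In that case, by Lemma~\ref{lem-geom}(a) and (c), there are $m\le n$ and $S\in X_m$ with $\theta^m\le Cr$ and $B(z,2r)\subset\cN(S)$. By Lemma~\ref{lem-type}, $\cN(S)$ contains at most $C\lambda^{n-m}$ tiles of $X_n$. Their total mass is at most $C\lambda^{-m}\le Cr^\alpha$. The bound passes to $\mu$.
\end{proof}

\subsection{Flat tilings}

\begin{proof}[Proof of Proposition~\ref{prop-flat}]
Let $(U,\psi)$ be a chart as in the definition of $q$-flatness.

(a) Take $n$ with $f^n(U)=\Sph$, and let $z,z'\in U$ satisfy $f^n(z)=f^n(z')$. On a slit neighborhood of $z$ small enough that $f^n$ can be lifted, and restricted to a sector where $f^n$ is injective, there is a branch $g$ of $f^{-n}\circ f^n$ that tends to $z'$ at $z$. It lies in $\Gamma_0$, so it is affine in the coordinate $\psi$. It therefore extends conformally across $z$, and $f^n$ has the same local degree at $z$ and $z'$. Call this degree $\nu_n(f^n(z))$. Taking for $g$ a generator of the local deck group at $z$ shows that this degree divides $q$.

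Thus $\nu_n$ takes values among the divisors of $q$, equals $1$ off the postcritical set, and satisfies $\nu_{n+1}(f(x))=\deg_x(f)\,\nu_n(x)$. There are finitely many such functions, so $\nu_n=\nu_{n+k}$ for some $n$ and some $k\ge1$. Then $f^k$ is a self-covering of the orbifold $(\Sph,\nu_n)$, which must have Euler characteristic $0$. This characterizes $f^k$, and hence $f$, as a Latt\`es map with this orbifold~\cite{Mil}. If $q=2$, the only possible signature is $(2,2,2,2)$.

(b) The disk $U$ contains a copy $x$ of the given vertex, together with the tiles around it. Let $T$ and $T'$ be two of these tiles that share an edge $e$ at $x$. By the symmetry of the rule, $\Gamma_0$ contains two maps taking $\inte T$ to $\inte T'$: the rotation $R_x$ by one step about $x$, and the half-turn $R_e$ about $e$. The map $R_e^{-1}R_x$ rotates $T$ by one step.

In the coordinate $\psi$ these three maps are affine, so their derivatives are $e^{\pm2\pi i/d}$, $-1$ and $e^{\pm2\pi i/p}$. Hence $\pm1/p\pm1/d\equiv1/2$ modulo $1$. This forces $1/p+1/d=1/2$, contrary to the hypothesis.
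\end{proof}

\section{Proofs of main results}

In this section we assume Theorem~\ref{thm-hom}, which is proved in Section~\ref{sec-hom}. Sections~\ref{sec-square} and~\ref{sec-ring} prove Theorem~\ref{thm-main}. Sections~\ref{sec-walk} and~\ref{sec-packing} prove Theorem~\ref{thm-walk}.

\subsection{Convergence of the square tilings}\label{sec-square}

We use Rad\'o's theorem~\cite[Theorem 2.11]{Pom}: if parameterized Jordan curves converge uniformly to a Jordan curve, then the normalized Riemann maps onto their interiors converge uniformly on the closed disk.

\begin{lem}\label{lem-quad}
Consider the fat or the skinny energy, with constant $\sigma$, and let $(Q_n)$ approximate $Q$. Let $v_n$, with values in $[0,1]$, minimize $\sum_{T\subset Q_n}E_T(v)$ subject to $v=0$ at the sites on the bottom and $v=1$ at the sites on the top. Then the minimum tends to $\sigma w$, and $v_n\to\im F$ locally uniformly in $\inte Q$.
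\end{lem}

\begin{proof}
Rotate the sphere so that $Q\subset\C$.

\medskip\noindent\textit{Step 1: upper bound.}
Fix a small $\delta>0$. Apply Rad\'o's theorem to Jordan domains decreasing to $Q$. This gives a univalent map $G$, defined near $Q$, with $|G-F|<\delta$ on $Q$. Choose a neighborhood $O$ of $Q$, compactly contained in the domain of $G$, such that $G(O)$ lies within distance $\delta$ of the rectangle.

Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,2\delta]$, $\beta=1$ on $[1-2\delta,\infty)$ and $\beta'\le1+C\delta$. Then $\phi=\beta(\im G)$ satisfies $\int_O|\nabla\phi|^2\le w+C\delta$. Apply Theorem~\ref{thm-hom}(ii) with $U=O\cap\{\delta<\im G<1-\delta\}$. For large $n$, the function $\phi+\chi_n$ has the required boundary values, and it is constant on each tile of $Q_n$ not contained in $U$. Letting $\ep,\delta\to0$, we see that the $\limsup$ of the minima is at most $\sigma w$.

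\medskip\noindent\textit{Step 2: lower bound and identification of the limit.}
Extend $F$ to a homeomorphism of $\C$, and put $Q^\delta=F^{-1}([\delta,w-\delta]\times[-\delta,1+\delta])$. Let $F_\delta:Q^\delta\to[0,w_\delta]\times[0,1]$ be its conformal map. By Rad\'o's theorem, $w_\delta\to w$ and $F_\delta\to F$ locally uniformly in $\inte Q$ as $\delta\to0$.

At the sites outside $Q_n$, set $v_n=0$ where $\im F<1/2$ and $v_n=1$ elsewhere. For large $n$, $v_n$ is then constant on each tile that lies in $Q^\delta$ and is not a tile of $Q_n$. Given any subsequence, pass to a further one along which the minima converge to some $\ell\le\sigma w$ and $\bar v_n\to u$ in $L^2_{\rm loc}(\inte Q^\delta)$ for a sequence of values $\delta\to0$. By Theorem~\ref{thm-hom}(i), $\sigma\int_{\inte Q^\delta}|\nabla u|^2\le\ell$.

The function $u$ equals $0$ near the bottom of $Q^\delta$ and $1$ near its top. Computing in the rectangle $F_\delta(Q^\delta)$, we get
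\[
0\le\int_{\inte Q^\delta}|\nabla(u-\im F_\delta)|^2=\int_{\inte Q^\delta}|\nabla u|^2-w_\delta\le\ell/\sigma-w_\delta .
\]
Let $\delta\to0$. Then $\ell=\sigma w$, and $u-\im F$ is constant in $\inte Q$. The constant is $0$ because $0\le u\le1$.

\medskip\noindent\textit{Step 3: equicontinuity.}
Fix $z\in\inte Q$ and a small $r$. Apply Lemma~\ref{lem-circle} to the weight $\osc_Tv_n$ on $Q_n$. On the tiles meeting the resulting circle, the values of $v_n$ lie in an interval $J$ of length $C/\sqrt{\log(1/r)}$.

Replace each value inside the circle by the nearest point of $J$. No oscillation increases. If any value changes, then some tile inside the circle has one value in $J$ and one outside $J$, and its oscillation strictly decreases. This contradicts minimality. So all values in $B(z,r)$ lie in $J$, and the convergence in Step 2 is locally uniform.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem~\ref{thm-main}]
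We first recall the duality of~\cite{Sch,CFP94}. Call a fat chain from bottom to top a \emph{flow}, and a skinny chain from left to right a \emph{cut}. By planarity, a set of tiles shares a tile with every flow if and only if it contains a cut.

Put $v(e)=0$ for an edge $e$ on the bottom. For any other edge, let $v(e)$ be the minimum of $1$ and of $y_n(T)$ over the tiles $T\supset e$. Then $v=1$ on the top and $\osc_Tv\le\rho_n(T)$. Conversely, the oscillations of any function with these boundary values give each flow length at least $1$. So $v$ minimizes the fat energy, the minimum is $a_n$, and $\osc_Tv=\rho_n(T)$.

For a cut $\gamma$ and $s>0$, the weight $(\rho_n+s1_\gamma)/(1+s)$ gives each flow length at least $1$. Differentiating its area at $s=0$ shows that $\gamma$ has $\rho_n$-length at least $a_n$. Put $v^*=0$ at the vertices on the left side. At any other vertex $x$, let $v^*(x)$ be the minimum of $1$ and of $x_n(T)/a_n$ over the tiles $T\ni x$. Then $v^*=1$ on the right side and $\osc_Tv^*\le\rho_n(T)/a_n$. So the skinny energy of $v^*$ is at most $1/a_n$.

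Let $v'$ be any function on the vertices with the same boundary values as $v^*$. For each $h\in(0,1)$, the tiles with $\min_Tv\le h\le\max_Tv$ meet every flow, so they contain a cut. Integrating over $h$ gives $\sum_T\rho_n(T)\osc_Tv'\ge1$. By Cauchy--Schwarz, $v'$ has energy at least $1/a_n$. Thus $v^*$ is a minimizer, with energy $1/a_n$.

Apply Lemma~\ref{lem-quad} to $v$, and to $v^*$ with the sides rotated. We obtain
\[
a_n\to\sigma_{\rm f}w,\qquad1/a_n\to\sigma_{\rm s}/w,\qquad v\to\im F,\qquad v^*\to\re F/w .
\]
In particular $\rho_n\to0$ locally uniformly in $\inte Q$, and on compact subsets the truncations at $1$ are eventually inactive. There $y_n(T)$ and $x_n(T)$ are within $\rho_n(T)$ of the values of $v$ and $a_nv^*$ on $T$. This proves part 2 with $\sigma=\sigma_{\rm f}$.
\end{proof}

\begin{lem}\label{lem-dual}
We have $\sigma_{\rm f}\sigma_{\rm s}=1$ and $\sigma_{\rm f}\le1$. If all degrees are at most $3$, then $\sigma_{\rm f}=1$.
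\end{lem}

\begin{proof}
The first claim follows from the preceding proof once some quadrilateral has an approximation. Take a Euclidean square, and four simple edge paths that closely follow its slightly prolonged sides. In each horizontal path, keep a minimal subpath joining the two vertical paths. Connecting the endpoints along the vertical paths gives $\partial Q_n$.

Given a function on vertices, assign to each edge the value at one of its endpoints. No oscillation increases, so Theorem~\ref{thm-hom} gives $\sigma_{\rm f}\le\sigma_{\rm s}$. Now suppose that the degrees are at most $3$, and let $v$ be a function on edges. Any two tiles at a vertex share an edge, so their intervals $[\min_Tv,\max_Tv]$ have a common point. Assigning this value to the vertex shows that $\sigma_{\rm s}\le\sigma_{\rm f}$.
\end{proof}

\subsection{Convergence of the combinatorial moduli}\label{sec-ring}

For a ring $A$, let $K_0$ and $K_1$ be the closures of the two complementary components. Let $\capa_n(A)$ be the least value of $E_n(v)$ subject to $v=i$ at the sites in $K_i$. Below, $A'$ and $A''$ denote rings with $A'\subset\inte A$ and $A\subset\inte A''$, each inclusion being a homotopy equivalence. Their moduli can be taken arbitrarily close to $\Mod A$.

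\begin{lem}\label{lem-cap}
For each energy, $\capa_n(A)\to\sigma/\Mod A$, where $\sigma$ is the constant of that energy.
\end{lem}

\begin{proof}
The number $1/\Mod A$ is the infimum of $\int|\nabla\phi|^2$ over smooth $\phi$ equal to $i$ near $K_i$. So Theorem~\ref{thm-hom}(ii), with $U=\inte A$, gives the upper bound. For the lower bound, take minimizers with values in $[0,1]$. Any subsequential limit equals $i$ on $\inte K_i$, so its Dirichlet integral is at least $1/\Mod A''$ for every $A''$. Now apply Theorem~\ref{thm-hom}(i).
\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{thm-main}]
Use superscripts f and s for the fat and skinny capacities. By Lemmas~\ref{lem-dual} and~\ref{lem-cap}, it suffices to show that for large $n$,
\begin{equation}\label{eq-sandwich}
\capa_n^{\rm f}(A'')\le\frac1{M_n(A)}\le\capa_n^{\rm f}(A'),\qquad
\frac1{\capa_n^{\rm s}(A')}\le m_n(A)\le\frac1{\capa_n^{\rm s}(A'')} .
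\end{equation}

Let $\rho$ be a weight as in the definition of $M_n(A)$. A fat chain crossing $A''$ contains a curve that crosses $A$ and meets only tiles of the chain. So the fat chain distance from the sites in $K_0''$, truncated at $1$, is a competitor for $\capa_n^{\rm f}(A'')$ with $\osc_T\le\rho(T)$. Conversely, the oscillations of a competitor for $\capa_n^{\rm f}(A')$ give length at least $1$ to each curve crossing $A$. This proves the first pair of inequalities.

Next let $\rho$ be a weight as in the definition of $m_n(A)$, and let $v$ attain $\capa_n^{\rm s}(A')$. For almost every $h\in(0,1)$, the edges across which $v-h$ changes sign separate a vertex in $K_0$ from a vertex in $K_1$. A minimal separating subset is dual to a simple closed curve. This curve meets only tiles with $\min_Tv<h<\max_Tv$. Such tiles meet $A'$, so the curve lies in $\inte A$ and is non-contractible there. Its length is at least $1$. Integrating over $h$ gives $\sum_T\rho(T)\osc_Tv\ge1$, and Cauchy--Schwarz gives the third inequality.

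Finally, let $v$ attain $\capa_n^{\rm s}(A'')$, and let $\gamma$ be a non-contractible closed curve in $A$. Let $O$ be the component of $\Sph\setminus\gamma$ containing $K_1''$. For $s>0$, the function $(v+s1_O)/(1+s)$ is a competitor. Its oscillation on $T$ is at most $(\osc_Tv+s1_{T\cap\gamma\ne\emptyset})/(1+s)$. Letting $s\to0$ and using minimality, we get
\[
\sum_{T\cap\gamma\ne\emptyset}\osc_Tv\ge\capa_n^{\rm s}(A'').
\]
So the weight $\osc_Tv/\capa_n^{\rm s}(A'')$ is allowed in the definition of $m_n(A)$. Its area is $1/\capa_n^{\rm s}(A'')$, which proves the last inequality in~\eqref{eq-sandwich}.
\end{proof}

\subsection{Random walk converges to time-changed Brownian motion}\label{sec-walk}

In this subsection $E_n$ is the graph energy and $\sigma=\sigma_{\rm g}$. The rescaled walk has discrete generator
\[
L_nv(x)=\mu_n(x)^{-1}\sum_{y\sim x}(v(y)-v(x)),
\]
and $E_n(v)=-\int vL_nv\,d\mu_n$. We write $\mu_n(v)$ for $\int v\,d\mu_n$. We will prove convergence of generators in the uniform norm.

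\begin{lem}\label{lem-exit}
We have $\|v-\mu_n(v)\|_{L^4(\mu_n)}\le CE_n(v)^{1/2}$ for all $v$. If $V$ is a set of vertices with $\mu_n(V)\le1/2$, and $\tau$ solves $L_n\tau=-1$ on $V$ and $\tau=0$ off $V$, then $0\le\tau\le C\mu_n(V)^{1/2}$.
\end{lem}

\begin{proof}
Adams' trace inequality~\cite{Ada} states the following in two dimensions. If a measure $\nu$ gives mass at most $Cr^\alpha$ to disks of radius $r$, and $1<p<2$, then $W^{1,p}$ embeds in $L^{s}(\nu)$ for $s=\alpha p/(2-p)$, provided $s>p$. Take $p$ close to $2$, and use Lemma~\ref{lem-measure} and the Poincar\'e inequality. For a suitable constant $b$, this gives $\|I_nv-b\|_{L^4(\widetilde\mu_n)}\le C\|\nabla I_nv\|_{L^2}$. The first claim now follows from~\eqref{eq-interp}.

In particular, $\|v\|_{L^4(\mu_n)}\le CE_n(v)^{1/2}$ if $v$ vanishes off $V$. The maximum principle gives $\tau\ge0$. For $k\ge0$, let $v=(\tau-k)_+$ and $p(k)=\mu_n(\tau>k)$. Then
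\[
c\|v\|_{L^4(\mu_n)}^2\le E_n(v)\le-\int vL_n\tau\,d\mu_n=\int v\,d\mu_n\le\|v\|_{L^4(\mu_n)}\,p(k)^{3/4}.
\]
So $p(k')\le C(k'-k)^{-4}p(k)^3$ for $k'>k$. We conclude by Stampacchia's iteration. Take $k_i=(1-2^{-i})C_1\mu_n(V)^{1/2}$ with $C_1$ large. By induction, $p(k_i)\le4^{-i}\mu_n(V)$ for all $i$, which gives the bound on $\tau$.
\end{proof}

Let $\mathcal D$ be the set of continuous $u$ such that $\sigma\Delta u=\zeta\mu$, as distributions, for some continuous $\zeta$. Put $\cL u=\zeta$. This is well defined because $\mu$ has full support.

The Green function of the sphere has a logarithmic singularity. So signed measures whose total variations satisfy a common bound $Cr^\alpha$ on disks have equicontinuous potentials. For such measures, weak convergence implies uniform convergence of the potentials.

Let $\mathcal B$ be spherical Brownian motion with generator $\sigma\Delta$. Since $\mu$ has bounded potential, it is the Revuz measure of a continuous additive functional $\mathcal A$ of $\mathcal B$, defined for every starting point~\cite[Section 5.1]{FOT}. The limit in Theorem~\ref{thm-walk} is $Z_t=\mathcal B_{s(t)}$, where $s(t)=\inf\{s:\mathcal A_s>t\}$.

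\begin{lem}\label{lem-feller}
The operator $(\cL,\mathcal D)$ generates a Feller semigroup. The corresponding process is $Z$, and it has continuous paths.
\end{lem}

\begin{proof}
We check the hypotheses of the Hille--Yosida theorem~\cite[Theorem 4.2.2]{EK}.

\medskip\noindent\textbf{Density.}
Choose a continuous $\beta\ge0$ with compact support in the disk $B$ of Lemma~\ref{lem-geom}(e) and with $\mu(\beta)=1$. Let $\nu_T=(h_T)_*(\beta\mu)$. This is a probability measure on $T$. By Lemma~\ref{lem-measure}, it has a continuous density with respect to $\mu$, and it gives mass at most $C(r/d_T)^\alpha$ to disks of radius $r$.

For smooth $\phi$, consider the measures $\sum_{T\in X_n}\big(\int_T\sigma\Delta\phi\big)\nu_T$. They have total mass $0$ and converge weakly to $\sigma\Delta\phi$. On a disk of radius $r$, the tiles with $d_T\le r$ contribute total variation at most $Cr^2$. The boundedly many other tiles contribute at most $Cr^\alpha$. So the potentials of these measures, which lie in $\mathcal D$, converge uniformly to $\phi$ after normalization.

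\medskip\noindent\textbf{Positive maximum principle.}
Suppose that $u\in\mathcal D$ has a maximum at $z$ and that $\cL u(z)>0$. Then $u$ is subharmonic near $z$, hence constant near $z$. This contradicts $\cL u(z)>0$.

\medskip\noindent\textbf{Range.}
For continuous $\zeta$, let $G\zeta$ be the solution of $-\cL G\zeta=\zeta-\mu(\zeta)$ with $\mu(G\zeta)=0$. The operator $G$ is bounded in the uniform norm. For small $\kappa>0$ we can therefore solve $u_0=G(\zeta-\kappa u_0)$. Then $u=u_0+\mu(\zeta)/\kappa$ satisfies $(\kappa-\cL)u=\zeta$.

\medskip
For $u\in\mathcal D$, the process $u(\mathcal B_s)-\int_0^s\cL u(\mathcal B)\,d\mathcal A$ is a martingale from each starting point $z$. It is bounded up to time $s(t)$, which is finite by recurrence. Stopping at $s(0)$ and using density, we get $\mathcal B_{s(0)}=z$ almost surely. Brownian motion does not return to its starting point, so $s(0)=0$. By the Markov property, $\mathcal A$ is strictly increasing, and so $Z$ is continuous. Stopping at $s(t)$ shows that $Z$ solves the martingale problem for $\cL$, whose solution is unique~\cite[Theorem 4.4.1]{EK}.
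\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{thm-walk}]
By Lemma~\ref{lem-feller} and~\cite[Theorems 1.6.5 and 4.2.12]{EK}, it suffices to find, for each $u\in\mathcal D$, functions $u_n$ with $u_n\to u$ and $L_nu_n\to\cL u$ uniformly on the vertices. Put $\zeta=\cL u$ and $\zeta_n=\zeta-\mu_n(\zeta)$. Since $\mu(\zeta)=0$, we have $\zeta_n\to\zeta$ uniformly. Define $u_n$ by $L_nu_n=\zeta_n$ and $\mu_n(u_n)=\mu(u)$. By Lemma~\ref{lem-exit}, $E_n(u_n)\le CE_n(u_n)^{1/2}$, so the energies are bounded.

Fix $z$ and a small $r$, and apply Lemma~\ref{lem-circle} to the weight $\osc_Tu_n$. On the tiles meeting the resulting circle, $u_n$ takes values in an interval $J$ of length $C/\sqrt{\log(1/r)}$. Let $V$ be the set of the remaining vertices inside the circle. For large $n$ we have $\mu_n(V)\le Cr^{\alpha/2}$. By the maximum principle and Lemma~\ref{lem-exit}, the values of $u_n$ on $V$ lie within $\|\zeta_n\|_\infty\max\tau\le Cr^{\alpha/4}$ of $J$. So every subsequence of $(u_n)$ has a further subsequence converging uniformly to a continuous function $u_\infty$, which lies in $H^1$ by~\eqref{eq-coercive}.

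It remains to show that $u_\infty=u$. Let $\phi$ be smooth, and take $\chi_n$ from Theorem~\ref{thm-hom}(ii) with $U=\Sph$. We may assume that $\chi_n\to0$ uniformly, for the following reason. Since $\bar\chi_n\to0$ and $E_n(\chi_n)$ is bounded, $\sum_Td_T^2\max_T|\chi_n|^2\to0$. So if $\delta_n\to0$ slowly, the sum of $d_T^2$ over the tiles where $|\chi_n|$ exceeds $\delta_n$ tends to $0$. Truncate $\chi_n$ at $\pm\delta_n$. On each edge, the new increment of $\phi+\chi_n$ lies between the old increment and the increment of $\phi$, and only those tiles are affected. So the energy grows by $o(1)$.

Now $u_n$ minimizes $E_n(v)+2\int\zeta_nv\,d\mu_n$. Compare it with $\phi+\chi_n$, use Theorem~\ref{thm-hom}(i), and let $\ep\to0$. We get
\[
\sigma\int|\nabla u_\infty|^2+2\int\zeta u_\infty\,d\mu\le\sigma\int|\nabla\phi|^2+2\int\zeta\phi\,d\mu .
\]
By mollification, this holds for all continuous $\phi\in H^1$. Hence $\sigma\Delta u_\infty=\zeta\mu$. Also $\mu(u_\infty)=\mu(u)$, so $u_\infty=u$.
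\end{proof}

\subsection{Convergence of the circle packings}\label{sec-packing}

We use the following case of a theorem of He and Schramm~\cite{HS}. Let $\Omega$ and $\Omega'$ be bounded simply connected domains. Let $P_n\subset\Omega$ and $P_n'\subset\Omega'$ be circle packings with the same oriented nerve, a triangulated closed disk. Suppose that the radii tend to $0$, that the boundary circles approach $\partial\Omega$ and $\partial\Omega'$, and that the carriers exhaust the two domains. Then every non-constant locally uniform limit of the piecewise affine maps from $P_n$ to $P_n'$ is conformal.

\begin{proof}[Proof of part 2 of Theorem~\ref{thm-walk}]
Choose an orientation-preserving homeomorphism $\Phi_n$ of $\Sph$ that sends each vertex $x$ of $\mathcal T_n$ into $\inte D_x$ and each edge $xy$ into $D_x\cup D_y$. Apply a M\"obius map so that $\Phi_n$ fixes $0$, $1$ and $\infty$.

\medskip\noindent\textit{Step 1: compactness.}
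The weight $\rho(T)=\sum_{x\in T}\operatorname{diam}D_x$ has bounded area, because the disks have disjoint interiors. Apply Lemma~\ref{lem-circle} at a point $z$. The boundaries of the tiles meeting the resulting circle form a connected set. This set separates $B(z,r/2)$ from the complement of $B(z,2\sqrt r)$, and its image under $\Phi_n$ lies in a disk $D$ of radius $C/\sqrt{\log(1/r)}$.

The complement of $B(z,2\sqrt r)$ contains two of the three fixed points, so its image meets $\Sph\setminus D$. Therefore $\Phi_n(B(z,r/2))\subset D$, and $(\Phi_n)$ is equicontinuous. Each $D_x$ lies in the image of the star of $x$, so the radii tend to $0$ uniformly. It now suffices to show that every subsequential limit $\Phi$ is the identity.

\medskip\noindent\textit{Step 2: $\Phi$ is a homeomorphism of class $H^1$.}
For smooth $\phi$, the graph energy of $\phi\circ\Phi_n$ is at most $C\sum_x(\osc_{D_x}\phi)^2\le C\int|\nabla\phi|^2+o(1)$. By~\eqref{eq-coercive},
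\[
\int|\nabla(\phi\circ\Phi)|^2\le C\int|\nabla\phi|^2 .
\]
So $\Phi\in H^1$. As a uniform limit of homeomorphisms of the sphere, $\Phi$ is onto and has connected fibers. Suppose that a fiber $\Phi^{-1}(y)$ is not a point. Take $\phi$ with $\phi(y)=1$, with small support, and with arbitrarily small energy. Then $\phi\circ\Phi$ is continuous, equals $1$ on a fixed continuum, vanishes on a fixed disk, and has arbitrarily small energy. This is impossible, since a nondegenerate continuum has positive capacity.

\medskip\noindent\textit{Step 3: $\Phi$ is conformal.}
Let $g\in\Gamma_0$, and let $V$ be a small disk whose closure lies in the domain of $g$, with $V$ and $g(V)$ bounded. Take subcomplexes of $\mathcal T_n$ that are closed disks and exhaust $V$. Let them do so slowly enough that their circles lie in $\Phi(V)$, and that the circles of the corresponding subcomplexes in $g(V)$ lie in $\Phi(g(V))$. By the He--Schramm theorem, $\Phi\circ g\circ\Phi^{-1}$ is conformal on $\Phi(V)$.

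By the Gehring--Lehto theorem~\cite{LV}, $\Phi$ is differentiable almost everywhere. It preserves orientation, so $|\bar\partial\Phi|\le|\partial\Phi|$. Put $b=\bar\partial\Phi/\partial\Phi$, with $0/0=0$. By the chain rule, $\bar b=(g'/|g'|)^2\,\bar b\circ g$ for all $g\in\Gamma_0$. Lemma~\ref{lem-ergodic} gives $b=0$. Thus $\bar\partial\Phi=0$, and $\Phi$ is a M\"obius map fixing three points.
\end{proof}

\begin{remark}\label{rem-lattes}
Let $\Theta:\C\to\Sph$ be the quotient by the maps $z\mapsto\pm z+k$, $k\in\mathbb Z[i]$. Define $f$ by $f(\Theta(z))=\Theta((2+i)z)$. Let $X_0$ be the image of the grid $\frac12\mathbb Z[i]$ with one family of parallel diagonals; this is a tetrahedron. Then $X_n$ lifts to the same triangulated grid multiplied by $(2+i)^{-n}$.

Steps 1 and 2 above do not use non-flatness, so subsequential limits $\Phi$ exist. The doubly periodic packing of the lift makes all its triangles equilateral. Comparing with this packing by the He--Schramm theorem, we find that $\Phi\circ\Theta$ has constant Beltrami coefficient $b_0\lim\big(\frac{2-i}{2+i}\big)^n$, where $b_0\ne0$ and the limit is along the subsequence. Since $\frac{2-i}{2+i}$ is not a root of unity, there is a whole circle of distinct limits.
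\end{remark}

\section{Homogenization of the discrete energies}\label{sec-hom}

We now prove Theorem~\ref{thm-hom}. We first show that subsequential limits of the energies are integral functionals. We then show that each limit is a multiple of the Dirichlet integral, and finally that the multiple is unique.

\subsection{Subsequential limits}\label{sec-compact}

Fix a subsequence. For $u\in L^2(\Sph)$ and open $U$, let $\cE^-(u,U)$ be the infimum of $\liminf E_n(v_n,U)$ over all sequences with $\bar v_n\to u$ in $L^2$. Define $\cE^+$ in the same way with $\limsup$. These are the lower and upper $\Gamma$-limits, and they are lower semicontinuous in $u$.

Every sequence of functionals on a separable metric space has a $\Gamma$-convergent subsequence~\cite[Theorem 8.5]{DM}. So, after passing to a further subsequence, $\cE^-(\cdot,U)=\cE^+(\cdot,U)$ for all finite unions $U$ of disks from a countable base. We call such a subsequence \emph{convergent}, and we define its limit by
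\[
\cE(u,U)=\sup_{U'\Subset U}\cE^-(u,U')=\sup_{U'\Subset U}\cE^+(u,U').
\]

\begin{lem}\label{lem-rep}
There is a measurable function $W(z,\xi)\asymp|\xi|^2$ on $\C\times\C$, convex and $2$-homogeneous in $\xi$, such that
\[
\cE(u,U)=\int_UW(z,\nabla u(z))\,dz
\]
for all $u\in H^1(\Sph)$ and all open $U$. Here the gradient and the area element are Euclidean. For the graph energy, $W(z,\cdot)$ is a quadratic form.
\end{lem}

\begin{proof}
By~\eqref{eq-coercive}, \eqref{eq-smooth} and lower semicontinuity, $\cE(u,U)\asymp\int_U|\nabla u|^2$.

We next show how to glue two sequences. Let $\eta:\Sph\to[0,1]$ be smooth. Since $E_T^{1/2}$ is a seminorm,
\begin{equation}\label{eq-glue}
E_T\big(\eta v+(1-\eta)v'\big)^{1/2}\le\Big(\eta(x_T)E_T(v)+(1-\eta(x_T))E_T(v')\Big)^{1/2}+C(\osc_T\eta)\max_T|v-v'| .
\end{equation}
Also, summing over any set of tiles of $X_n$,
\begin{equation}\label{eq-error}
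\sum d_T^2\max_T|v-v'|^2\le C\|\bar v-\bar v'\|_{L^2}^2+C\big(\max_Td_T^2\big)\sum\big(E_T(v)+E_T(v')\big).
\end{equation}
Let $U'\Subset U$, and let $V$ be open. Choose $\eta$ with compact support in $U$ and equal to $1$ near the closure of $U'$. For large $n$, a tile in $U'\cup V$ lies in $U$ unless $\eta=0$ on it, and it lies in $V$ unless $\eta=1$ on it. Apply~\eqref{eq-glue} to two sequences converging to $u$, with bounded energies in $U$ and in $V$ respectively. The squares of the error terms have sum $o(1)$, by~\eqref{eq-error}. Therefore
\[
\cE^+(u,U'\cup V)\le\cE^+(u,U)+\cE^+(u,V).
\]

So $\cE(u,\cdot)$ is subadditive. By its definition it is increasing, inner regular, and superadditive on disjoint sets. By the De Giorgi--Letta criterion~\cite[Theorem 14.23]{DM}, it is the restriction of a Borel measure. The same cutoff shows that $\cE(u,U)$ depends only on $u|_U$.

We now use the Buttazzo--Dal Maso representation theorem~\cite[Theorem 9.1]{BD}. It concerns a nonnegative functional on $H^1$ of a bounded domain that is local, is a measure in $U$, is weakly lower semicontinuous in $u$, is unchanged by adding constants to $u$, and is at most $C\int_U(1+|\nabla u|^2)$. It states that such a functional equals $\int_UW(z,\nabla u)$ for a Carath\'eodory function $W$, convex in $\xi$ when $u$ is scalar. We apply it on an increasing sequence of disks in $\C$. The point $\infty$ carries no mass.

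Testing with linear functions and differentiating with respect to area gives the homogeneity of $W$ and its bounds. A $\Gamma$-limit of nonnegative quadratic forms is a quadratic form~\cite[Theorem 11.10]{DM}, which gives the last claim.
\end{proof}

\subsection{Isotropy of the limit}

\begin{lem}\label{lem-iso}
Under the hypothesis of Theorem~\ref{thm-hom}, each convergent subsequence $(n_i)$ has $W(z,\xi)=\sigma|\xi|^2$ for a constant $\sigma>0$. Statements (i) and (ii) hold along $(n_i)$ with this $\sigma$. If $j\ge0$ and $(n_i+j)$ is also convergent, then it has the same constant.
\end{lem}

\begin{proof}
Suppose that $(n_i)$ and $(n_i+j)$ are convergent, with limits $\cE,\cE'$ and integrands $W,W'$. Let $g\in\Gamma_j$, and let $U$ be compactly contained in its domain. For large $n$, the map $g$ matches the tiles, edges and vertices of $X_n$ near $U$ with those of $X_{n+j}$ near $g(U)$. Transporting functions by this matching preserves energy. It also preserves local $L^2$ convergence of sequences of bounded energy, since changing $x_T$ changes $\bar v$ by at most $\osc_Tv$. Hence $\cE(u\circ g,U)=\cE'(u,g(U))$.

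Take $u$ linear with gradient $\xi$, so that $u\circ g$ has gradient $\overline{g'}\xi$. After a change of variables we obtain
\begin{equation}\label{eq-cov}
W'(g(z),\xi)=W\big(z,e^{-i\arg g'(z)}\xi\big)\qquad\text{for a.e.\ $z$ and all $\xi$.}
\end{equation}

First take $j=0$, and consider the Fourier coefficients
\[
\omega_q(z)=\int_0^{2\pi}W(z,e^{it})e^{-iqt}\,dt,\qquad q\ge0 .
\]
By~\eqref{eq-cov}, $\omega_q=(g'/|g'|)^q\,\omega_q\circ g$ for all $g\in\Gamma_0$. Lemma~\ref{lem-ergodic} shows that $\omega_0$ is constant and that $\omega_q=0$ unless $(X_n)$ is $q$-flat. For the graph energy, only $q=0$ and $q=2$ can occur. So $W=\sigma|\xi|^2$.

Each $\Gamma_j$ is nonempty, since it contains $h_S\circ h_T^{-1}$ for $T\in X_0$ and $S\in X_j$. So~\eqref{eq-cov} also proves the last claim.

Statement (i) follows from the definition of $\cE$. Indeed, given $U'\Subset U$, multiply $v_n$ by a cutoff that is supported in $U$ and equals $1$ near the closure of $U'$. Then let $U'$ increase to $U$.

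For (ii), choose $U'\Subset U''\Subset U$ such that $\int_{U\setminus U'}|\nabla\phi|^2$ is small. Take $\bar v_n\to\phi$ with $\limsup E_n(v_n,U'')\le\sigma\int_U|\nabla\phi|^2+\ep/2$. Put $\chi_n=\eta(v_n-\phi)$, where $\eta$ is supported in $U''$ and equals $1$ near the closure of $U'$. By~\eqref{eq-glue}, \eqref{eq-error} and~\eqref{eq-smooth},
\[
\limsup E_n(\phi+\chi_n,U)\le\sigma\int_U|\nabla\phi|^2+\ep/2+C\int_{U\setminus U'}|\nabla\phi|^2 .\qedhere
\]
\end{proof}

\subsection{Uniqueness of the constant}

\begin{prop}\label{prop-unique}
All convergent subsequences have the same constant.
\end{prop}

\begin{proof}
Let $\mathcal K$ and $\mathcal K'$ be convergent subsequences with constants $\sigma$ and $\sigma'$. By symmetry, it suffices to prove $\sigma'\le\sigma$. After thinning $\mathcal K$, each shifted sequence $\mathcal K+n_a$ is convergent. Its constant is $\sigma$, by Lemma~\ref{lem-iso}. Let $u$ be a smooth function equal to $\re z$ near the closure of the unit disk $\mathbb D$, and fix $\ep>0$.

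\medskip\noindent\textit{Step 1: correctors in the model tiles.}
For large $m$, and $T\in X_m$ meeting $\mathbb D$, put $u_T=(u\circ g_T-u(x_T))/d_T$. These functions are harmonic and uniformly bounded on $\cN(T_a)$. So they form a precompact family in $C^1$ of a fixed compact neighborhood of $T_a$.

Choose a finite $\delta$-net in this family. Apply (ii) along $\mathcal K+n_a$, with $U=\inte T_a$, to each element of the net. A perturbation of size $\delta$ in $C^1$ changes the square root of the energy by at most $C\delta$. Taking $\delta$ small, we obtain a single $k\in\mathcal K$, independent of $m$ and $T$, and functions $\chi_T$ from a finite list, such that
\begin{equation}\label{eq-model}
E_{n_a+k}(u_T+\chi_T,\inte T_a)\le\sigma\int_{T_a}|\nabla u_T|^2+\ep .
\end{equation}
We take $k$ so large that the tiles of $X_{n_a+k}$ meeting $T_a$ lie in the fixed compact neighborhood, and that $\chi_T$ vanishes on every tile not contained in $\inte T_a$. By Lemma~\ref{lem-geom}(d), we may also assume that the tiles meeting $\partial T_a$ have total area at most $\ep$.

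\medskip\noindent\textit{Step 2: copying the correctors.}
Let $n\in\mathcal K'$ be large, and put $m=n-k$. For each $T\in X_m$ meeting $\mathbb D$, use $g_T$ to transport $u(x_T)+d_T(u_T+\chi_T)$ to the sites of the tiles of $X_n$ contained in $\inte T$. At all other sites use the values of $u$. Call the resulting function $v_n$. The $\chi_T$ are uniformly bounded, so $v_n\to u$ uniformly.

By~\eqref{eq-model} and the conformal invariance of the Dirichlet integral, the tiles of $X_n$ contained in $\inte T$ contribute at most $\sigma\int_T|\nabla u|^2+\ep d_T^2$ to the energy.

Any other tile $S\subset\mathbb D$ of $X_n$ meets some $\partial T$. The values of $v_n$ at its sites are values of $u$ at points of $S$, so $E_S(v_n)\le Cd_S^2\le C\operatorname{area}(S)$. By Koebe distortion, the tiles meeting $\partial T$ have total area at most $C\ep d_T^2$.

Since $\sum_Td_T^2\le C$, summing these bounds gives
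\[
\sigma'\pi\le\liminf_{n\in\mathcal K'}E_n(v_n,\mathbb D)\le\sigma\pi+C\ep .
\]
Now let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hom}]
Every subsequence has a convergent further subsequence, and all of these have the same constant $\sigma$. This gives (i).

Let $\phi$ be smooth and $U''\Subset U$. For each $\delta>0$, the same observation shows that along the full sequence
\[
\limsup_n\ \inf\{E_n(v,U''):\|\bar v-\phi\|_{L^2}<\delta\}\le\sigma\int_U|\nabla\phi|^2 .
\]
Letting $\delta\to0$ slowly with $n$ provides the sequence $v_n$ used in the proof of (ii) in Lemma~\ref{lem-iso}. That proof now gives (ii) along the full sequence.
\end{proof}

\section{Possible extensions}

\noindent\textbf{The constants.}
Our proof gives no rate of convergence. It also does not evaluate $\sigma_{\rm g}$, or $\sigma$ when some degrees exceed $3$. We do not know either constant for the pentagonal rule.

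\medskip\noindent\textbf{Flat tilings.}
Lemma~\ref{lem-rep} and relation~\eqref{eq-cov} hold for flat tilings too. It would be natural to determine which integrands arise for Latt\`es maps. Remark~\ref{rem-lattes} indicates that one should allow the integrand to rotate with $n$.

\medskip\noindent\textbf{Hyperbolic groups.}
Cannon's motivating examples are covers of the boundary of a hyperbolic group by overlapping shadows. We expect an analog of Theorem~\ref{thm-hom} for cocompact Kleinian groups. One would need a substitute for Lemma~\ref{lem-geom}(e), which we have not proved in that setting.

\appendix

\section{Ergodicity at Lebesgue typical points}\label{sec-ergodic}

The following lemma was used in Lemma~\ref{lem-iso} and in Section~\ref{sec-packing}. Its proof relies only on Lemma~\ref{lem-geom}(e).

\begin{lem}\label{lem-ergodic}
Let $q\ge0$ be an integer, and let $\omega:\C\to\C$ be bounded and measurable. For a conformal map $g$, write $g^*\omega=(g'/|g'|)^q\,\omega\circ g$. Suppose that $g^*\omega=\omega$ almost everywhere on the domain of $g$, for every $g\in\Gamma_0$. If $q=0$, then $\omega$ is almost everywhere constant. If $q\ge1$ and $(X_n)$ is not $q$-flat, then $\omega=0$ almost everywhere.
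\end{lem}

\begin{proof}
Let $z$ be a Lebesgue point of $\omega$. Choose tiles $T_n\in X_n$ containing $z$, and put $h_n=h_{T_n}$. The set $h_n(B)$ lies within distance $d_{T_n}$ of $z$, and $|h_n'|\asymp d_{T_n}$. Hence
\begin{equation}\label{eq-zoom}
\omega\circ h_n\to\omega(z)\qquad\text{in }L^1(B).
\end{equation}

Suppose that $q=0$. Let $\widetilde z$ be another Lebesgue point, with maps $\widetilde h_n$. Both $h_n$ and $\widetilde h_n$ have shift $n+j_0$, so $\widetilde h_n\circ h_n^{-1}\in\Gamma_0$. Thus $\omega\circ h_n=\omega\circ\widetilde h_n$ almost everywhere, and~\eqref{eq-zoom} gives $\omega(z)=\omega(\widetilde z)$.

Now suppose that $q\ge1$ and $\omega(z)\ne0$. The maps $(h_n-z)/d_{T_n}$ are uniformly bounded and uniformly bi-Lipschitz on $B$. Along a subsequence they converge to a univalent map $\psi$. By~\eqref{eq-zoom},
\[
h_n^*\omega\to\omega(z)\,(\psi'/|\psi'|)^q\qquad\text{in }L^1(B).
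\]
Let $g\in\Gamma_0$ have domain and range in $B$. Then $h_n\circ g\circ h_n^{-1}\in\Gamma_0$, so $g^*h_n^*\omega=h_n^*\omega$. Passing to the limit, we find that $((\psi\circ g)'/\psi')^q$ is positive. It is also holomorphic, so it is constant. Thus $\psi\circ g\circ\psi^{-1}$ is affine, and the $q$th power of its derivative is positive. This says that $(X_n)$ is $q$-flat.
\end{proof}

\end{document}
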